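\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\M}{\mathbf M}
\newcommand{\w}{\mathbf w}
\newcommand{\GG}{\mathbb G}
\newcommand{\VV}{\mathbb V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\e}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
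\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Radiative transfer and diffusion of waves\\ in random media of arbitrary contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper derives the radiative transfer equation and the heat equation from the wave equation with a random coefficient in dimension $d\ge2$, without any weak-coupling or low-density assumption. If the uniformly elliptic coefficient is a local function of independent variables and has correlation length $\eps$, then the energy of a wave of wavelength of order one obeys a linear Boltzmann equation at times of order $\eps^{-d}$. The collision kernel is given by the fluctuation tensor of elliptic homogenization. If this tensor is nondegenerate, as it is for scalar random checkerboards, the energy diffuses for $\eps^{-d}\ll t\le\eps^{-d-\gamma}$ with some $\gamma>0$. Both limits hold in probability and without averaging in time. The proof uses a localized orthogonal decomposition (LOD) to turn the strongly heterogeneous medium into a weakly disordered one.
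\end{abstract}

\section{Introduction}

We consider the wave equation
\begin{equation}\label{e:wave}
 \partial_t^2u-\ddiv\A(x/\eps)\nabla u=0
\end{equation}
in $\R^d$, $d\ge2$. The coefficient $\A$ is a stationary random field of arbitrary contrast, and the correlation length $\eps$ is small compared with the wavelength. We ask where the energy of the wave is located after it has been scattered many times.

For moderate times the medium acts like a homogeneous one. Benoit and Gloria \cite{BG} and Duerinckx, Gloria and Ruf \cite{DGR} extended this description, with dispersive corrections, to times almost of order $\eps^{-\lfloor d/2\rfloor}$. Rayleigh's theory suggests that collisions occur at the much later time $\eps^{-d}$. From then on the energy is expected to obey a radiative transfer equation, and later a diffusion equation \cite{RPK,Sheng}. The rigorous derivations of such equations from a static medium use a small parameter in the medium itself. Kinetic limits are known for weak random potentials \cite{Spohn,EY}, for dilute scatterers \cite{EE} and for classical waves in weakly random media \cite{LS,Butz}. Diffusion beyond the kinetic time is known for weak potentials, see \cite{ESY,Hernandez} and, for the lattice in all dimensions $d\ge2$ in a time-averaged sense, \cite{BDH}. Long waves in strongly heterogeneous media are well understood in the layered case \cite{FGPS}. To our knowledge, neither limit has been obtained for \eqref{e:wave} in $d\ge2$ when both the contrast and the density of the heterogeneities are of order one.

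The key idea of this paper comes from the error analysis of a numerical method by Fischer, Gallistl and Peterseim \cite{FGP}. The LOD \cite{MP,AHP} eliminates the fine scales of an elliptic operator and leaves an exponentially decaying matrix on a mesh of size $H$. In \cite{FGP} it is shown that the entries of this matrix fluctuate only by $(\eps/H)^{d/2}$, up to logarithms and a localization error. The proof combines a sensitivity formula, a concentration inequality, and a Schur complement representation through which large-scale regularity applies to the correctors. We apply the same reasoning to the Helmholtz operator, with frequency-dependent correctors as in \cite{P17}, and we keep the fluctuations instead of averaging them out. This rewrites the resolvent of \eqref{e:wave} exactly as that of a lattice model with disorder of strength $\eps^{d/2}$.

To analyze the lattice model we follow the strategy that Black, Drogin and Hern\'andez \cite{BDH} developed for the Anderson model with independent Gaussian potential. A square-root cancellation in the spirit of Bourgain \cite{Bourgain} gives an $L^4$ bound on the resolvent. This bound gives concentration, and concentration closes self-consistent equations of the kind used in random matrix theory \cite{EKYY,AEK}. Our disorder is non-Gaussian, correlated, off-diagonal and dependent on the spectral parameter. In order to reach fixed times we also have to solve the equations with two different spectral parameters. We therefore give this part in full.

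The outcome is the following. Let $\bar A$ be the homogenized matrix and $\omega(\xi)=(\xi\cdot\bar A\xi)^{1/2}$. In the variables $\tau=\eps^dt$ and $X=\eps^dx$, the phase-space energy density converges in probability to the solution of
\begin{equation}\label{e:rte}
 \partial_\tau\mathsf W+\nabla\omega\cdot\nabla_X\mathsf W
 =\frac{\pi}{2\omega(\xi)^2}\int\cQ(\xi,\xi')\big(\mathsf W(\xi')-\mathsf W(\xi)\big)\,
 \delta\big(\omega(\xi')-\omega(\xi)\big)\,\frac{d\xi'}{(2\pi)^d}.
\end{equation}
The biquadratic form $\cQ$ is built from the correctors and takes the place of the power spectrum of $\A$ in the weak-coupling theory. If $\cQ$ is nondegenerate, then for $\eps^{-d}\ll t\le\eps^{-d-\gamma}$ the energy at frequency $\omega$ spreads like a Gaussian, with a diffusion matrix proportional to $\eps^{-d}\omega^{-d-1}$. The exponent $\gamma>0$ depends only on $d$ and has not been optimized. We do not obtain convergence rates, and we make no claim about $t\to\infty$ at fixed $\eps$.

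Section~\ref{s:model} describes the model and the observables. Section~\ref{s:lod} constructs the coarse operator. Section~\ref{s:analysis} states the statistical assumptions and the main result and contains the proofs.

\bigskip
Constants $c,C>0$, including those hidden in $\lesssim$, do not depend on $\eps$. Scalar products $\langle\cdot,\cdot\rangle$ are antilinear in the first argument, whereas the dot product is bilinear. The symbol $\|\cdot\|$ denotes the $L^2$ norm on $\R^d$ or $\Z^d$ and the induced operator norm, and $\Im X=(X-X^*)/2i$. We write $\hat\psi(\xi)=\int e^{-ix\cdot\xi}\psi\,dx$, likewise on $\Z^d$, and $d^*\xi=(2\pi)^{-d}d\xi$. The measure $\delta(k)\,d\xi$ is the surface measure of $\{k=0\}$ divided by $|\nabla k|$.

\section{Model problem}\label{s:model}

Let $d\ge2$. Let $\A$ be a random field of real symmetric matrices on a probability space $\Omega$ such that, for some $\Lambda<\infty$,
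\begin{equation}\label{e:ell}
 |\xi|^2\le\xi\cdot\A(x)\xi\le\Lambda|\xi|^2\qquad\text{for all }x,\xi\in\R^d.
\end{equation}
Set $\A_\eps=\A(\cdot/\eps)$, let $L=L_\eps=-\ddiv\A_\eps\nabla$ be the associated self-adjoint operator on $L^2(\R^d)$, and let $U(t)=e^{-it\sqrt L}$. If $u$ solves \eqref{e:wave} with $u(0)=0$ and $\partial_tu(0)=\psi_\eps$, then
\[
 \partial_tu(t)-i\sqrt L\,u(t)=U(t)\psi_\eps .
\]
For real data, $|U(t)\psi_\eps|^2$ is a density of the conserved energy $\int|\partial_tu|^2+\nabla u\cdot\A_\eps\nabla u$. Throughout the paper the data are deterministic and satisfy
\begin{equation}\label{e:data}
 \|\psi_\eps\|\le1,\qquad
 \lim_{R\to\infty}\sup_\eps\int_{|\xi|\notin[1/R,R]}|\hat\psi_\eps|^2\,d\xi=0 .
\end{equation}
Any fixed normalized $\psi\in L^2(\R^d)$ is allowed. For $p\in\R^d$ and a bounded function $\beta$ we define the random variable
\[
 \cW_\eps(t;p,\beta):=\big\langle U(t)\psi_\eps,\;e^{ip\cdot x}\beta(-i\nabla)\,U(t)\psi_\eps\big\rangle .
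\]
It tests the distribution of energy in phase space with $e^{ip\cdot x}\beta(\xi)$. At $t=0$ it is deterministic.

\section{The coarse operator}\label{s:lod}

This section uses only \eqref{e:ell}. The mesh size is normalized to one. It will be restored by scaling in Subsection~\ref{sss:end}.

\subsection{Lattice notation}

For $x\in\Z^d$ let $T_x=x+[0,1)^d$, and let $\e_x\in L^2(\Z^d)$ be the unit vector at $x$. Define $P:L^2(\R^d)\to L^2(\Z^d)$ by $(Pv)_x=\int_{T_x}v$. Its adjoint $P^*$ is the isometric extension by piecewise constants, and
\begin{equation}\label{e:poincare}
 \|v-P^*Pv\|_{L^2(T_x)}\le\pi^{-1}\|\nabla v\|_{L^2(T_x)} .
\end{equation}
The fine-scale space is $W=\{w\in H^1(\R^d):Pw=0\}$. Fix $\mathsf b\in C_c^\infty((0,1)^d)$ with integral one and set $\mathcal Bf=\sum_xf_x\mathsf b(\cdot-x)$, so that $P\mathcal B=1$.

For $p\in\R^d$ and a bounded function $\beta$ on the torus $\mathbb T^d=[-\pi,\pi]^d$, let $\Op_p(\beta)$ be the matrix with entries
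\[
 e^{ip\cdot x}\int_{\mathbb T^d}e^{i(x-y)\cdot\xi}\beta(\xi)\,d^*\xi .
\]
We call $\beta$ its symbol. Its norm is $\|\beta\|_\infty$. Every bounded matrix $X$ with $X_{x+a,y+a}=e^{ip\cdot a}X_{xy}$ for all $a\in\Z^d$ has this form, and $\Op_0(\phi)\Op_p(\beta)=\Op_p(\phi(\cdot+p)\beta)$.

\subsection{Frequency-dependent orthogonal decomposition}

For $z\in\mathbb C$ with $|z|\le2$ consider the symmetric bilinear form
\[
 \mathfrak a_z(v,w)=\int\nabla v\cdot\A_\eps\nabla w-zvw .
\]
By \eqref{e:poincare}, $\Re\mathfrak a_z(w,\bar w)\gtrsim\|w\|_{H^1}^2$ on $W$. Hence there is a unique $\varphi_x\in H^1(\R^d)$ with
\[
 P\varphi_x=\e_x,\qquad\mathfrak a_z(\varphi_x,w)=0\quad\text{for all }w\in W .
\]
The \emph{coarse operator} is the symmetric matrix $K(z)$ with entries $K_{xy}(z)=\mathfrak a_z(\varphi_x,\varphi_y)$. It is analytic in $z$ and satisfies $K(\bar z)=K(z)^*$.

\begin{lemma}[properties of the coarse operator]\label{l:lod}
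For $|z|\le2$, with constants that depend only on $d$ and $\Lambda$,
\begin{gather}
 \|\varphi_x\|_{H^1(T_y)}+\|\varphi_x\|_{L^\infty(T_y)}+|K_{xy}|\lesssim e^{-c|x-y|},\label{e:decay}\\
 (L-z)\varphi_x=P^*K(z)\e_x.\label{e:schur}
\end{gather}
If primes refer to a second coefficient and a second spectral parameter, then
\begin{equation}\label{e:sens}
 K_{xy}-K'_{xy}=\int\nabla\varphi_x\cdot(\A_\eps-\A_\eps')\nabla\varphi_y'-(z-z')\int\varphi_x\varphi_y' .
\end{equation}
For real $z$ we have $\partial_zK(z)\le-1$. For $\Im z>0$ we have $\Im K(z)\le-\Im z$ and
\begin{equation}\label{e:G}
 G(z):=K(z)^{-1}=P(L-z)^{-1}P^* .
\end{equation}
\end{lemma}

\begin{proof}
Write $\varphi_x=\mathcal B\e_x+w$ with $w\in W$. Let $\rho=\exp(\theta\min\{|\cdot-x|,N\})$ with $0<\theta\le1$, and let $v=(1-\mathcal BP)(\rho^2\bar w)\in W$. Since $w$ has mean zero on each cell, $|(P(\rho^2\bar w))_y|\lesssim\theta\rho(y)^2\|\nabla w\|_{L^2(T_y)}$. Together with \eqref{e:poincare} this gives
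\[
 (1-2\pi^{-2}-C\theta)\|\rho\nabla w\|^2\le\Re\mathfrak a_z(w,v)=-\Re\mathfrak a_z(\mathcal B\e_x,v)\lesssim\|\rho\nabla w\| .
\]
We fix a small $\theta$ and let $N\to\infty$ to obtain the $H^1$ bound.

For every $v\in H^1$ we have $\mathfrak a_z(\varphi_x,v)=\mathfrak a_z(\varphi_x,\mathcal BPv)$. The choice $v=\varphi_y$ gives $K_{xy}=\mathfrak a_z(\varphi_x,\mathcal B\e_y)$ and hence the bound on $K_{xy}$. General $v$ then gives \eqref{e:schur}. By Kato's inequality, $L|\varphi_x|\le2|\varphi_x|+|P^*K\e_x|$. The local maximum principle \cite[Theorem~8.17]{GT} yields the $L^\infty$ bound.

Identity \eqref{e:sens} is the difference of $K_{xy}=\mathfrak a_z(\varphi_x,\varphi_y')$ and $K'_{xy}=\mathfrak a'_{z'}(\varphi_x,\varphi_y')$. The Gram matrix of the $\varphi_x$ is at least $1$, because $\|\sum_xf_x\varphi_x\|\ge\|P\sum_xf_x\varphi_x\|=\|f\|$. The two inequalities therefore follow from \eqref{e:sens} with $z'\to z$ and with $z'=\bar z$. In particular $K(z)$ is invertible for $\Im z>0$, and \eqref{e:G} follows from \eqref{e:schur}.
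\end{proof}

\section{Kinetic analysis}\label{s:analysis}

\subsection{Key assumptions}

Let $\w=(\w_b)_{b\in\Z^d}$ be independent, identically distributed random variables with values in a measurable space. We assume that $\A(x)=\mathsf a(\w,x)$ for a measurable function $\mathsf a$ with the following properties.
\begin{itemize}
\item[(A1)] \emph{Ellipticity.} The matrices $\mathsf a(\w,x)$ are symmetric and satisfy \eqref{e:ell}.
\item[(A2)] \emph{Stationarity.} $\mathsf a(\w,x+b)=\mathsf a(\w_{\cdot+b},x)$ for all $b\in\Z^d$.
\item[(A3)] \emph{Locality.} There is $r\ge1$ such that $\mathsf a(\w,x)$ depends only on the $\w_b$ with $|b-x|<r$.
\end{itemize}
Examples are random checkerboards, Poisson inclusions of bounded size, and functions of white noise convolved with a compactly supported kernel.

\subsection{Review of homogenization and concentration results}

The first proposition is classical, see \cite{PV,JKO,MT}.

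\begin{proposition}[qualitative homogenization]\label{p:hom}
There is a unique stationary matrix field $\F\in L^2(\Omega;L^2_{\rm loc})$ with curl-free columns, $\ddiv\A\F=0$ and $\E\int_{T_0}\F=\mathrm{Id}$. The field $\F\xi$ is the limit in $L^2(\Omega\times T_0)$, as $s\downarrow0$, of $\xi+\nabla\phi_s$, where $\phi_s$ is the stationary solution of $s\phi_s=\ddiv\A(\xi+\nabla\phi_s)$. The matrix $\bar A=\E\int_{T_0}\A\F$ is symmetric and satisfies \eqref{e:ell}.

Almost surely the following holds. If $v_\eps\rightharpoonup v$ in $H^1(\R^d)$ along a sequence $\eps\to0$ and $L_\eps v_\eps$ is bounded in $L^2$, then $L_\eps v_\eps\rightharpoonup-\ddiv\bar A\nabla v$. If in addition $\nabla v$ is continuous, then $\nabla v_\eps-\F(\cdot/\eps)\nabla v\to0$ in $L^2_{\rm loc}$.
\end{proposition}

The next statement is a weak form of the large-scale Lipschitz estimate of \cite{AS}, see \cite[Theorem~3.3]{AKM}.

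\begin{proposition}[large-scale regularity]\label{p:lip}
There is a random variable $\mathcal Y\ge1$ with finite moments of all orders such that $\fint_{B_r}|\nabla v|^2\le\mathcal Y^2\fint_{B_R}|\nabla v|^2$ whenever $R\ge r$ and $\ddiv\A\nabla v=0$ in $B_R$.
\end{proposition}

Letting $R\to\infty$ and using the ergodic theorem, we obtain $\|\F\|_{L^2(B_r)}\lesssim\mathcal Y$.

For a function $X$ of $\w$, let $X^b$ be its value after $\w_b$ is replaced by an independent copy $\w_b'$, and set $\Delta_bX=X-X^b$. Let $\mathcal F_b$ be generated by $\w_b$ and its lexicographic predecessors. Orthogonality of martingale differences and Burkholder's inequality give, for $J\subset\Z^d$ and $N\ge2$,
\begin{gather}
 \operatorname{Cov}(X,X')=\sum_b\E\Big[\E[\Delta_bX|\mathcal F_b]\;\E[\Delta_bX'|\mathcal F_b]\Big],\label{e:cov}\\
 \big\|X-\E[X|\w_b,\,b\notin J]\big\|_{L^N(\Omega)}^2\le C_N\sum_{b\in J}\|\Delta_bX\|_{L^N(\Omega)}^2.\label{e:ES}
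\end{gather}
For $N=2$ this is the Efron--Stein inequality. It also applies when the variables are resampled in disjoint groups.

Finally we recall the matrix Bernstein inequality \cite[Theorem~1.6]{Tropp}. Let $X_j$ be independent centered $N\times N$ matrices with $\|X_j\|\le R$, and suppose that $\sum\E X_jX_j^*$ and $\sum\E X_j^*X_j$ have norm at most $v$. Then
\begin{equation}\label{e:bernstein}
 \mathbb P\Big(\Big\|\sum X_j\Big\|\ge s\Big)\le2N\exp\Big(-\frac{s^2/2}{v+Rs/3}\Big).
\end{equation}

\subsection{Main result}

Let $\omega(\xi)=(\xi\cdot\bar A\xi)^{1/2}$. We call its level sets \emph{shells}.

\begin{definition}[collision operator]\label{d:coll}
Let $\M$ be the symmetric part of the random matrix
\[
 \E\Big[\int_{B_r}\F^{\mathsf T}(\A-\A^0)\F^0\,dx\,\Big|\,\mathcal F_0\Big],
\]
and let $\cQ(\xi,\xi')=\E[(\xi\cdot\M\xi')^2]$. For $q\in\R^d$ define
\begin{gather*}
 (\cJ\beta)(\xi)=\frac{\pi}{2\omega(\xi)^2}\int\cQ(\xi,\xi')\beta(\xi')\,\delta\big(\omega(\xi')-\omega(\xi)\big)\,d^*\xi',\\
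 \sigma=\cJ1,\qquad\cL_q=iq\cdot\nabla\omega-\sigma+\cJ .
\end{gather*}
The medium is \emph{nondegenerate} if $\cQ(\xi,\xi)>0$ for all $\xi\ne0$.
\end{definition}

The formula for $\cQ$ is the continuum analogue of the martingale formula of \cite{BSW} for the fluctuations of the effective conductance. See \cite{DGO} for the role of this tensor in elliptic homogenization. The scattering rate $\sigma$ is homogeneous of degree $d+1$.

On each shell, $\cL_0$ generates a Markov jump process, so $e^{\tau\cL_q}$ is a contraction in the maximum norm. The process is reversible for the measure $\delta(\omega(\xi')-\omega(\xi))\,d\xi'$. We write $\langle\beta\rangle(\xi)$ for the average of $\beta$ with respect to this measure.

Suppose that the medium is nondegenerate. The shell is connected and $\cQ>0$ near the diagonal, so some power $\cJ^N$ has a strictly positive kernel. Since $e^{\cL_0}\ge e^{-\max\sigma}\cJ^N/N!$ in the sense of kernels, $e^{\cL_0}$ strictly contracts the oscillation of functions on the shell. Hence
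\[
 q\cdot\mathsf D(\xi)q:=\int_0^\infty\big\langle(q\cdot\nabla\omega)\,e^{s\cL_0}(q\cdot\nabla\omega)\big\rangle(\xi)\,ds
\]
defines a symmetric matrix $\mathsf D(\xi)$. It equals $\omega(\xi)^{-d-1}$ times a constant positive definite matrix.

\begin{theorem}[radiative transfer and diffusion]\label{t:main}
There is $\gamma=\gamma(d)>0$ with the following property. Assume (A1)--(A3) and \eqref{e:data}, and let $\beta$ be bounded and continuous on $\R^d$. Let $t_\eps=\eps^{-d}\tau_\eps\ge0$ and $p_\eps=\eps^dq_\eps$, and let $\eps\to0$.
\begin{itemize}
\item[(a)] If $\tau_\eps\to\tau<\infty$ and $q_\eps\to q$, then
\[
 \E\,\big|\cW_\eps(t_\eps;p_\eps,\beta)-\cW_\eps(0;p_\eps,e^{\tau\cL_q}\beta)\big|\to0 .
\]
\item[(b)] If the medium is nondegenerate, $\tau_\eps\to\infty$, $\tau_\eps\le\eps^{-\gamma}$ and $\sqrt{\tau_\eps}\,q_\eps\to q$, then
\[
 \E\,\big|\cW_\eps(t_\eps;p_\eps,\beta)-\cW_\eps\big(0;p_\eps,e^{-q\cdot\mathsf Dq}\langle\beta\rangle\big)\big|\to0 .
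\]
\end{itemize}
\end{theorem}

Part (a) is the dual form of \eqref{e:rte}. Indeed, suppose that the data have a Wigner measure $\mathsf W_0$, in the sense that $\cW_\eps(0;\eps^dq,\beta)\to\int e^{iq\cdot X}\beta(\xi)\,d\mathsf W_0$ for all $q$ and $\beta$. Then $\cW_\eps(\eps^{-d}\tau;\eps^dq,\beta)$ converges in probability to $\int e^{iq\cdot X}\beta(\xi)\,d\mathsf W_\tau$, where $\mathsf W_\tau$ solves \eqref{e:rte}. Part (b) has the following consequence for the spatial energy density.

\begin{corollary}[Gaussian spreading of the energy]\label{c:heat}
Let the medium satisfy (A1)--(A3) and be nondegenerate. Let $\psi\in L^2(\R^d)$, $\eps^dt_\eps\to\infty$ and $t_\eps\le\eps^{-d-\gamma}$. Then, for every bounded continuous $\phi$,
\[
 \int\phi\Big(\frac{x}{\sqrt{\eps^{-d}t_\eps}}\Big)\,|U(t_\eps)\psi|^2\,dx
 \;\to\;\int\Big(\int\phi\,d\mathcal N_{2\mathsf D(\xi)}\Big)|\hat\psi(\xi)|^2\,d^*\xi
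\]
in probability, where $\mathcal N_{2\mathsf D}$ is the centered Gaussian measure with covariance $2\mathsf D$.
\end{corollary}

\begin{proof}
For $\phi(X)=e^{iq\cdot X}$ this is part (b) with $\beta=1$. Fourier inversion and dominated convergence give the claim for $\phi\in C_c^\infty$. Both measures have total mass $\|\psi\|^2$, so the claim extends to all bounded continuous $\phi$.
\end{proof}

Nondegeneracy does not require a small contrast.

\begin{lemma}[checkerboards are nondegenerate]
Let $\A=\w_b\,\mathrm{Id}$ on $T_b$, where $\w_0\in[1,\Lambda]$ is not almost surely constant. Then the medium is nondegenerate.
\end{lemma}

\begin{proof}
Let $\xi\neq0$, $F=\F\xi$ and $\mathsf m=(\w_0-\w_0')\int_{T_0}F\cdot F^0$. The function $v=\phi_s-\phi_s^0$ belongs to $H^1(\R^d)$ and solves $sv-\ddiv\A^0\nabla v=\ddiv(\A-\A^0)(\xi+\nabla\phi_s)$. Testing with $v$ and letting $s\downarrow0$ gives
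\[
 \mathsf m\ge(\w_0-\w_0')\int_{T_0}|F|^2+\int_{T_0}|F-F^0|^2 .
\]
Exchanging $\w_0$ and $\w_0'$ changes the sign of $\mathsf m$. Hence
\[
 \E[\w_0\,\xi\cdot\M\xi]=\E[\w_0\mathsf m]=\E[(\w_0-\w_0')_+\mathsf m].
\]
If $\cQ(\xi,\xi)=0$, this expectation vanishes. Then $F=F^0=0$ on $T_0$ almost surely on $\{\w_0>\w_0'\}$, and by symmetry on $\{\w_0\ne\w_0'\}$. Given $\w$, the last event has positive probability. So $F=0$ on $T_0$ almost surely, which contradicts $\E\int_{T_0}F=\xi$.
\end{proof}

\subsection{Proof of the main result}

Subsections~\ref{sss:stat} and~\ref{sss:shell} determine the statistics of $K(z)$. Subsections~\ref{sss:apriori} and~\ref{sss:dyson} compute the first two moments of $G(z)$. Subsection~\ref{sss:time} returns to the time domain, and Subsection~\ref{sss:end} completes the proof.

Until Subsection~\ref{sss:end} we assume that $1/\eps$ is a large integer, so that $K(z)$ is stationary under $\Z^d$. We fix a compact set $\cK\subset\{0<\omega<1\}$ and a compact interval $I\subset(0,1)$ whose interior contains $\omega^2(\cK)$. We set
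\[
 h=\eps^d,\qquad V(z)=K(z)-\E K(z),\qquad\E K(z)=\Op_0(k_\eps(\cdot,z)).
\]
The basis functions and the symbol of the coarse operator for the constant coefficient $\bar A$ are denoted by $\varphi_x^{\rm hom}$ and $k_0$. By \eqref{e:decay}, \eqref{e:schur} and interior regularity, $\nabla\varphi^{\rm hom}_x$ is uniformly continuous and decays exponentially away from $x$.

\subsubsection{Fluctuations of the coarse operator}\label{sss:stat}

\begin{proposition}[size and covariance of the fluctuations]\label{p:stat}
For $|z|\le3/2$, $E\in I$ and $N<\infty$,
\begin{gather}
 \|\Delta_bK_{xy}(z)\|_{L^N(\Omega)}\le C_Nh\,e^{-c|x-\eps b|-c|y-\eps b|},\label{e:DeltaK}\\
 \|V_{xy}(z)\|_{L^N(\Omega)}+\|\partial_zV_{xy}(z)\|_{L^N(\Omega)}\le C_Nh^{1/2}e^{-c|x-y|},\label{e:Vmom}\\
 \big|\E[V_{xy}(E)V_{x'y'}(E)]\big|\lesssim h\,e^{-c\operatorname{diam}\{x,y,x',y'\}}.\label{e:Vcov}
\end{gather}
As $\eps\to0$, $k_\eps\to k_0$ with all derivatives, uniformly on $\mathbb T^d\times\{|z|\le3/2\}$. Moreover, uniformly in $E\in I$,
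\begin{equation}\label{e:covlim}
 h^{-1}\E[V_{xy}V_{x'y'}]\to\int_{\R^d}\E\big[(\nabla\varphi^{\rm hom}_x\cdot\M\nabla\varphi^{\rm hom}_y)(\nabla\varphi^{\rm hom}_{x'}\cdot\M\nabla\varphi^{\rm hom}_{y'})\big].
\end{equation}
\end{proposition}

\begin{proof}
Let $|z|\le2$ and $B^b=B_{\eps r}(\eps b)$. Let $\mathcal Y_b$ and $\M_b$ be the translates of $\mathcal Y$ and $\M$ by $b$. By \eqref{e:decay} and \eqref{e:schur}, $|L\varphi_x|\lesssim e^{-c|x-\eps b|}$ on $B_1(\eps b)$.

Choose $J$ with $\eps r\le2^{-J}<2\eps r$. For $0\le j\le J$ let $v_j\in H^1_0(B_{2^{-j}}(\eps b))$ solve $Lv_j=L\varphi_x$ in that ball. The root mean square of $\nabla v_j$ over the ball is $\lesssim2^{-j}e^{-c|x-\eps b|}$. We apply the rescaled Proposition~\ref{p:lip} to $\varphi_x-v_0$ and to each $v_{j-1}-v_j$, and sum over $j$. This gives
\begin{equation}\label{e:gradphi}
 h^{-1/2}\|\nabla\varphi_x\|_{L^2(B^b)}\lesssim\mathcal Y_b\,e^{-c|x-\eps b|}.
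\end{equation}
By \eqref{e:sens} and (A3),
\begin{equation}\label{e:DeltaKid}
 \Delta_bK_{xy}=\int_{B^b}\nabla\varphi_x\cdot(\A_\eps-\A_\eps^b)\nabla\varphi_y^b .
\end{equation}
Since $\varphi_y^b$ has the law of $\varphi_y$, H\"older's inequality gives \eqref{e:DeltaK}. Each cell contains $1/h$ points $\eps b$. Hence \eqref{e:ES} and Cauchy's estimate give \eqref{e:Vmom}, and \eqref{e:cov} gives \eqref{e:Vcov}.

By \eqref{e:schur} and Proposition~\ref{p:hom}, almost surely every weak limit point $\varphi$ of $\varphi_x$ satisfies $P\varphi=\e_x$, and $-\ddiv\bar A\nabla\varphi-z\varphi$ is constant on each cell. These two properties characterize $\varphi_x^{\rm hom}$. So $\varphi_x\rightharpoonup\varphi^{\rm hom}_x$, and by \eqref{e:schur} the entries $K_{xy}$ converge to their homogenized counterparts. The convergence of $k_\eps$ now follows from \eqref{e:decay} and Vitali's theorem.

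For \eqref{e:covlim} set
\[
 \rho_{x,b}=h^{-1/2}\big\|\nabla\varphi_x-\F(\cdot/\eps)\nabla\varphi_x^{\rm hom}(\eps b)\big\|_{L^2(B^b)}.
\]
By Proposition~\ref{p:hom} and the ergodic theorem, $h\sum_{|\eps b|\le R}\rho_{x,b}^2\to0$ almost surely for each $R$. By \eqref{e:gradphi}, $\rho_{x,b}\lesssim\mathcal Y_be^{-c|x-\eps b|}$. Uniform integrability then gives $h\sum_b\E\rho_{x,b}^4\to0$. We replace both gradients in \eqref{e:DeltaKid} by their approximations, using that $(\varphi_y^b,\F^b)$ has the law of $(\varphi_y,\F)$, and we symmetrize by means of $K_{xy}=K_{yx}$. The result is
\[
 h\sum_b\E\Big|h^{-1}\E[\Delta_bK_{xy}|\mathcal F_b]-\nabla\varphi_x^{\rm hom}(\eps b)\cdot\M_b\nabla\varphi_y^{\rm hom}(\eps b)\Big|^2\to0 .
\]
By \eqref{e:cov}, the left-hand side of \eqref{e:covlim} is thus a Riemann sum for the right-hand side, up to $o(1)$. The convergence is uniform in $E$ because the left-hand side is uniformly Lipschitz in $E$ by \eqref{e:Vmom}.
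\end{proof}

\subsubsection{The collision operator of the coarse model}\label{sss:shell}

Let $\mathsf s(\xi)=\int_{T_0}e^{i\xi\cdot x}dx$ and $Z_0=|\mathsf s|^2$. Then $Z_0>0$ on $[-\pi,\pi]^d$ and $0\le1-Z_0(\xi)\le|\xi|^2$. For $E\in I$ define
\begin{equation}\label{e:S}
 S_\eps(\xi,\xi';E)=h^{-1}\sum_{y,x',y'}\E[V_{0y}(E)V_{x'y'}(E)]\,e^{i(y-x')\cdot\xi'+iy'\cdot\xi}.
\end{equation}
By \eqref{e:Vcov}, all derivatives of $S_\eps$ in $(\xi,\xi')$ are bounded uniformly in $\eps$. Also, $hS_\eps$ is the limit of
\[
 |Q|^{-1}\,\E\Big|\sum_{x,y\in Q}V_{xy}e^{-ix\cdot\xi+iy\cdot\xi'}\Big|^2
\]
over large cubes $Q$. Hence $S_\eps$ is nonnegative and symmetric in $(\xi,\xi')$.

\begin{lemma}[values on the shell]\label{l:shell}
For $E\in I$ the zero set of $k_0(\cdot,E)$ is $\{\omega^2=E\}$. On this set $\nabla k_0=\nabla(\omega^2)/Z_0$ and $\partial_zk_0=-1/Z_0$. The functions $S_\eps$ converge uniformly to a continuous function $S_0$, and $Z_0(\xi)Z_0(\xi')S_0(\xi,\xi';E)=\cQ(\xi,\xi')$ if $\omega^2(\xi)=\omega^2(\xi')=E$.
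\end{lemma}

\begin{proof}
For $\xi\in[-\pi,\pi]^d$ let $\Phi_\xi=\sum_ye^{iy\cdot\xi}\varphi_y^{\rm hom}$. Then $e^{-i\xi\cdot x}\Phi_\xi$ is periodic and $\int_{T_0}\Phi_\xi=1$. By \eqref{e:schur}, $(-\ddiv\bar A\nabla-z)\Phi_\xi=k_0(\xi,z)$ on $T_0$. Hence
\[
 \big(\omega^2(\xi+m)-z\big)\int_{T_0}\Phi_\xi\,e^{-i(\xi+m)\cdot x}dx=k_0(\xi,z)\,\overline{\mathsf s(\xi+m)},\qquad m\in2\pi\Z^d .
\]
If $\omega^2(\xi)=E$, the case $m=0$ gives $k_0(\xi,E)=0$. Conversely, let $k_0(\xi,E)=0$. Since $\omega^2(\xi+m)\ge\pi^2$ for $m\ne0$, only the Fourier coefficient with $m=0$ can be nonzero. So $\Phi_\xi=e^{i\xi\cdot x}/\mathsf s(\xi)$ and $\omega^2(\xi)=E$. The case $m=0$ also shows that $k_0$ is $\omega^2-z$ times a smooth function which equals $1/Z_0$ on the shell. This gives the derivatives.

The convergence of $S_\eps$ follows from \eqref{e:Vcov} and \eqref{e:covlim}. Summing over $y,x',y'$ and then splitting the integral into cells, we find
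\[
 S_0=\int_{\R^d}\E\big[(\nabla\varphi_0^{\rm hom}\cdot\M\nabla\Phi_{\xi'})(\nabla\Phi_{-\xi'}\cdot\M\nabla\Phi_\xi)\big]
 =\int_{T_0}\E\big|\nabla\Phi_{-\xi'}\cdot\M\nabla\Phi_\xi\big|^2 .
\]
On the shell we insert the plane waves found above.
\end{proof}

By Lemma~\ref{l:shell} and the implicit function theorem, there is a smooth positive function $\omega_\eps$ near $\{\omega^2\in I\}$ such that $k_\eps(\cdot,\nu^2)$ vanishes exactly on $\{\omega_\eps=\nu\}$ whenever $\nu^2\in I$. It converges to $\omega$ with all derivatives. It is even, because $K$ is symmetric. For $\omega_\eps(\xi)=\omega_\eps(\xi')=\nu$ set
\[
 Z_\eps(\xi)=-1/\partial_zk_\eps(\xi,\nu^2),\qquad\cQ_\eps(\xi,\xi')=Z_\eps(\xi)Z_\eps(\xi')S_\eps(\xi,\xi';\nu^2).
\]
Then $Z_\eps-Z_0\to0$ and $\cQ_\eps-\cQ\to0$ uniformly. On $\{\omega_\eps=\nu\}$ we have
\begin{equation}\label{e:onshell}
 \nabla k_\eps=\frac{2\nu}{Z_\eps}\nabla\omega_\eps,\qquad
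 \delta\big(k_\eps(\cdot,\nu^2)\big)=\frac{Z_\eps}{2\nu}\,\delta(\omega_\eps-\nu).
\end{equation}
Define $\cJ_\eps$, $\sigma_\eps$, $\cL_q^\eps$ and $\langle\cdot\rangle_\eps$ as before, with $\omega_\eps,\cQ_\eps$ in place of $\omega,\cQ$. Again $\cL_0^\eps$ generates a reversible jump process on each level set of $\omega_\eps$, and $e^{\tau\cL^\eps_q}$ is a contraction.

\begin{lemma}[limits of the coarse semigroup]\label{l:semigroup}
Let $\beta$ be continuous. In case (a) of Theorem~\ref{t:main}, $e^{\tau_\eps\cL^\eps_{q_\eps}}\beta\to e^{\tau\cL_q}\beta$ uniformly on $\cK$. In case (b), even without an upper bound on $\tau_\eps$, it converges uniformly on $\cK$ to $e^{-q\cdot\mathsf Dq}\langle\beta\rangle$.
\end{lemma}

\begin{proof}
Identify $\{\omega_\eps=\nu\}$ with $\{\omega=\nu\}$ by radial projection. Then $\cL_0^\eps\to\cL_0$ in the operator norm on continuous functions, and $\nabla\omega_\eps\to\nabla\omega$, uniformly in $\nu$. This proves case (a).

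In case (b), $e^{\cL_0^\eps}$ contracts oscillations by a factor bounded away from one for small $\eps$, because $e^{\cL_0}$ does. Hence
\[
 \|e^{s\cL_0^\eps}\phi-\langle\phi\rangle_\eps\|_\infty\lesssim e^{-cs}\|\phi\|_\infty .
\]
The function $\mathsf v=q_\eps\cdot\nabla\omega_\eps$ is odd and so has mean zero. We can therefore solve
\[
 -\cL^\eps_0\phi_1=\mathsf v,\qquad\cL_0^\eps\phi_2=\mathsf v\phi_1-a_\eps,\qquad a_\eps:=\langle\mathsf v\phi_1\rangle_\eps\ge0,
\]
with $\phi_1=\int_0^\infty e^{s\cL_0^\eps}\mathsf v\,ds=O(|q_\eps|)$ and $\phi_2=O(|q_\eps|^2)$. Dominated convergence gives $\tau_\eps a_\eps\to q\cdot\mathsf Dq$. The function $\phi=1+i\phi_1+\phi_2$ satisfies $\cL^\eps_{q_\eps}\phi=-a_\eps\phi+O(|q_\eps|^3)$. By Duhamel's formula,
\[
 e^{s\cL^\eps_{q_\eps}}\beta=\langle\beta\rangle_\eps+O(s|q_\eps|+e^{-cs}),\qquad
 e^{s\cL^\eps_{q_\eps}}1=e^{-sa_\eps}+O(|q_\eps|+s|q_\eps|^3).
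\]
We use the first formula with $s=\tau_\eps^{1/4}$ and the second one for the remaining time.
\end{proof}

\subsubsection{Resolvent bounds}\label{sss:apriori}

We introduce an error parameter, an oversampling parameter and a spectral domain,
\[
 \mu=h^{1/(8d)},\qquad\ell=h^{-\kappa},\qquad
 \mathcal Z=\{E+i\eta:\ E\in I,\ \ell^{-2}h\le\eta\le\ell^2h\}.
\]
We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\ell^{C}Y$ for all small $\eps$, with an exponent $C$ that depends only on $d$. Finitely many such exponents occur below. We choose $\kappa=\kappa(d)>0$ so small that $\ell^C\mu^{1/4}\to0$ for all of them. The symbol $O(h^\infty)$ means $O(h^N)$ for every $N$.

A random matrix $X$ is called \emph{tame} if $|X_{xy}|\le\mathsf x(x-y)$ for a deterministic function $\mathsf x$ with $\sum_x\mathsf x(x)\le h^{-C}$. Products of tame matrices are tame. If $|X_{xy}|\lesssim e^{-c|x-y|}$ and $\Im X\le-\eta$ with $h^2\le\eta\le1$, then $X^{-1}$ is tame. This is the Combes--Thomas argument: conjugation with $e^{\theta\cdot x}$ changes $X$ by $O(|\theta|)$ in norm, so $|(X^{-1})_{xy}|\le2\eta^{-1}e^{-c\eta|x-y|}$.

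A random matrix $R$ is called \emph{negligible} if $\|R_{xy}\|_{L^N(\Omega)}\le C_Nh^N(1+|x-y|)^{-N}$ for all $N$. For tame $X,X'$, negligible $R$ and deterministic $f$, Minkowski's inequality gives
\begin{equation}\label{e:negl}
 \big(\E\|XRX'f\|^4\big)^{1/4}=O(h^\infty)\|f\| .
\end{equation}

Let $z=E+i\eta\in\mathcal Z$. We localize the fluctuations as follows. For $|x-y|>\ell$ set $\tilde V_{xy}=0$. Otherwise take the conditional expectation of $V_{xy}(E)$ given the $\w_b$ with $|\eps b-\frac{x+y}2|\le\ell$, truncate it at $\pm\ell h^{1/2}$, and subtract the mean. The resulting matrix $\tilde V=\tilde V(z)$ is real, symmetric, stationary and centered, and
\begin{equation}\label{e:Vtilde}
 |\tilde V_{xy}|\lesssim\min\{\ell h^{1/2},e^{-c|x-y|}\},\qquad\E\tilde V_{xy}^2\lesssim h .
\end{equation}
The entry $\tilde V_{xy}$ depends only on those $\w_b$ for which $\eps b$ is within distance $2\ell$ of both $x$ and $y$. By \eqref{e:ES}, \eqref{e:DeltaK} and \eqref{e:Vmom}, the matrix $V(E)-\tilde V$ is negligible.

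Let $\tilde G(z)=(\E K(z)+\tilde V)^{-1}$. Both $G(z)$ and $\tilde G(z)$ are tame and have norm at most $1/\eta$. By \eqref{e:Vmom}, the entries of $V(z)-V(E)$ are bounded in $L^N(\Omega)$ by $C_N\ell^2h^{3/2}e^{-c|x-y|}$. We split them according to whether they exceed $h^{5/4}e^{-c|x-y|}$. This writes $V(z)-V(E)$ as a negligible matrix plus a matrix of norm $\lesssim h^{5/4}$. The resolvent identity and \eqref{e:negl} give
\begin{equation}\label{e:GGt}
 h^2\,\E\|(G(z)-\tilde G(z))f\|^2\prec h^{1/2}\|f\|^2 .
\end{equation}

Set $\eta_0=\ell^{4d+3}h$ and $D=D(z)=\Op_0\big((k_\eps(\cdot,E)^2+\eta_0^2)^{-1/4}\big)$. We write $\|\cdot\|_s$ for the norm of $L^s(\Z^d)$.

\begin{lemma}[factorization of the resolvent]\label{l:factor}
Let $z\in\mathcal Z$. Then
\begin{equation}\label{e:D}
 \|D\|^2\le\eta_0^{-1},\qquad\|D\e_x\|^2\lesssim|\log h|,\qquad\|Df\|_4^4\prec\mu^2h^{-1}\|f\|^4 .
\end{equation}
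Moreover, there is a random matrix $\hat V$ such that $\tilde V-\hat V$ is negligible and $\hat G=(\E K(z)+\hat V)^{-1}$ is tame, and such that $\hat G=D\mathsf BD$ with $\|\mathsf B\|\prec1$ almost surely.
\end{lemma}

\begin{proof}
\emph{Step 1: proof of \eqref{e:D}.} The first bound is clear. For small $|s|$ the level sets $\{k_\eps(\cdot,E)=s\}$ are small smooth perturbations of an ellipsoid, so their curvatures are bounded below. The Fourier transforms of the measures $\delta(k_\eps-s)\,d\xi$ are therefore $O((1+|x|)^{-(d-1)/2})$ by stationary phase \cite[Chapter~VIII]{Stein}. Away from these level sets the symbol of $D^2$ is uniformly smooth. By the coarea formula and $d\ge2$, the convolution kernel of $D^2$ is $O(|\log h|(1+|x|)^{-1/2})$. This contains the second bound.

Split this kernel at $|x|=h^{-1/(2d)}$. The inner part has $L^2$ norm $\prec h^{-1/4}$. By Young's inequality it maps $L^{4/3}$ to $L^4$ with norm $\prec h^{-1/4}$. Its $L^1$ norm is at most $h^{-1}$, so the outer part has norm at most $2h^{-1}$ on $L^2$. The outer part maps $L^1$ to $L^\infty$ with norm $\prec\mu^2$. By interpolation, $D^2$ maps $L^{4/3}$ to $L^4$ with norm $\prec\mu h^{-1/2}$. Since $D^2=DD^*$, the third bound follows.

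\emph{Step 2: construction of $\hat V$.} Tile $\R^d$ with cubes $Q$ of side $h^{-2}$. Let $V^Q$ consist of the entries $\tilde V_{xy}$ with $\frac{x+y}2\in Q$. Then
\[
 DV^QD=\sum_{x,y}V^Q_{xy}\,(D\e_x)(D\e_y)^*
\]
acts on a space of dimension $\lesssim h^{-2d}$. Sort the pairs $(x,y)$ into $O(\ell^{2d})$ classes according to $y-x$ and to $x$ modulo $\lceil5\ell\rceil$. Within a class the summands are independent and centered. Also $\sum_x(D\e_x)(D\e_x)^*\le D^2$. By \eqref{e:Vtilde} and \eqref{e:D} we may apply \eqref{e:bernstein} to each class with
\[
 R\lesssim\ell h^{1/2}|\log h|,\qquad v\lesssim h|\log h|/\eta_0,\qquad s=c\ell^{-2d-1}.
\]
It follows that $\|DV^QD\|\le1/\ell$ except on an event of probability $O(h^\infty)$.

Let $\hat V$ be the sum of those $V^Q$ that satisfy this bound. Then $\tilde V-\hat V$ is negligible. Since $\hat V$ is real and symmetric and obeys the pointwise bound in \eqref{e:Vtilde}, $\hat G$ is tame and $\|\hat G\|\le1/\eta$. The derivatives of order $N$ of the symbol of $D$ are $O(h^{-N-1})$. Hence cutting off the kernel of $D$ at distance $h^{-2}$ changes $D$ by $O(h^\infty)$ in norm. After this cut-off, the matrices $DV^QD$ are supported in the enlarged cubes $5Q$, which have bounded overlap. Therefore $\|D\hat VD\|\lesssim1/\ell$.

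\emph{Step 3: inversion.} Since $|k_\eps(\cdot,z)-k_\eps(\cdot,E)|\le\eta_0/2$, the symbol of $D(\E K(z)-i\eta_0)D$ has modulus at least $1/2$. By Step 2,
\[
 G_1:=(\E K(z)+\hat V-i\eta_0)^{-1}=D\mathsf B_1D\qquad\text{with }\|\mathsf B_1\|\le4 .
\]
The resolvent identity gives $\hat G=G_1-i\eta_0G_1^2-\eta_0^2G_1\hat GG_1$. Hence $\hat G=D\mathsf BD$ with $\|\mathsf B\|\le20+16\eta_0/\eta\prec1$.
\end{proof}

\subsubsection{Self-consistent equations}\label{sss:dyson}

Let $z,z'\in\mathcal Z$. We call $O=\Op_p(\beta)$ \emph{admissible} if $|\beta|\le1$ and $\|\beta\|_{C^{d+1}}\le h^{-d-1}$. Such an $O$ is tame. To treat one and two resolvents at once, we use the block matrices
\[
 \mathbb K=\begin{pmatrix}\E K(z')^*&-hO\\0&\E K(z)\end{pmatrix},\qquad
 \VV=\begin{pmatrix}\tilde V(z')&0\\0&\tilde V(z)\end{pmatrix},\qquad
 \mathbb D=\begin{pmatrix}D(z')&0\\0&D(z)\end{pmatrix}
\]
and
\[
 \GG=(\mathbb K+\VV)^{-1}=\begin{pmatrix}\tilde G(z')^*&Y\\0&\tilde G(z)\end{pmatrix},\qquad Y=h\,\tilde G(z')^*O\tilde G(z).
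\]
Note that $\|\GG\|\prec h^{-1}$. For a deterministic matrix $X$ set $\mathcal S[X]=\E[\VV X\VV]$.

\begin{proposition}[concentration and Dyson equation]\label{p:dyson}
For $z,z'\in\mathcal Z$, admissible $O$ and deterministic $f,f'$,
\begin{gather}
 \|\GG_{xy}\|_{L^4(\Omega)}\prec1,\qquad\Var\langle f',\GG f\rangle\prec\mu^2\|\mathbb Df'\|^2\|\mathbb Df\|^2,\label{e:conc}\\
 \big\|(\mathbb K-\mathcal S[\E\GG])\,\E\GG-1\big\|\prec\mu.\label{e:dyson}
\end{gather}
\end{proposition}

\begin{proof}
Define $\hat\GG$ like $\GG$, with $\hat V$ in place of $\tilde V$. Since $h\|D(z')OD(z)\|\le1$, Lemma~\ref{l:factor} gives $\hat\GG=\mathbb D\mathbb B\mathbb D$ with $\|\mathbb B\|\prec1$. The difference $\GG-\hat\GG$ and its adjoint are covered by \eqref{e:negl}, and $\|f\|\lesssim\|\mathbb Df\|$. Hence \eqref{e:D} yields the first bound in \eqref{e:conc} and
\[
 \E\|\GG f\|_4^4+\E\|\GG^*f\|_4^4\prec\mu^2h^{-1}\|\mathbb Df\|^4 .
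\]

Resample the group of all $\w_b$ with $\eps b\in T_a$, and call the new resolvent $\GG^a$. Only entries of $\VV$ with indices within $3\ell$ of $a$ change. By the resolvent identity,
\[
 |\langle f',(\GG-\GG^a)f\rangle|\prec h^{1/2}\sum_{|x-a|,|y-a|\le3\ell}|(\GG^*f')_x|\,|(\GG^af)_y| .
\]
As $\GG^a$ has the law of $\GG$, the Efron--Stein and Cauchy--Schwarz inequalities give
\[
 \Var\langle f',\GG f\rangle\prec h\,\big(\E\|\GG^*f'\|_4^4\big)^{1/2}\big(\E\|\GG f\|_4^4\big)^{1/2}.
\]
This proves \eqref{e:conc}. In particular, the components of $\GG_{xy}$ have variance $\prec\mu^2$.

For \eqref{e:dyson} we start from $\mathbb K\,\E\GG f+\E[\VV\GG f]=f$. Fix $x$. Let $\VV_1,\GG_1$ be obtained by resampling the $\w_b$ with $|\eps b-x|\le2\ell$. Let $\VV_2,\GG_2$ be obtained by resampling, with another independent copy, the $\w_b$ with $|\eps b-x|\le6\ell$. Row $x$ of $\VV$ is centered and independent of $\VV_1$. Therefore
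\[
 \E(\VV\GG f)_x=\E\big(\VV(\GG-\GG_1)f\big)_x=-\E\big(\VV\GG(\VV-\VV_1)\GG_1f\big)_x .
\]
We replace first $\GG$ and then $\GG_1$ by $\GG_2$, using the resolvent identity. The matrices $\VV-\VV_1$, $\VV-\VV_2$ and $\VV_1-\VV_2$ are supported within $8\ell$ of $x$. Each error is thus a sum of $O_\prec(1)$ products. Every product has three factors of size $\prec h^{1/2}$, two resolvent entries, and one entry of $\GG_1f$ or $\GG_2f$ near $x$. By H\"older's inequality and \eqref{e:conc}, the total error is $\prec h^{3/2}\mathsf n_x$, where
\[
 \mathsf n_x^2=\sum_{|y-x|\le8\ell}\E|(\GG f)_y|^2 .
\]
Row $x$ of $\VV$ and the matrix $\VV-\VV_1$ involve only variables with $|\eps b-x|\le6\ell$. They are therefore jointly independent of $\GG_2$. Averaging over them, and using again that row $x$ is centered and independent of $\VV_1$, we get
\[
 \E\big(\VV\GG_2(\VV-\VV_1)\GG_2f\big)_x=\E\big(\mathcal S[\GG_2]\GG_2f\big)_x=\E\big(\mathcal S[\GG]\GG f\big)_x .
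\]
Here the linear map $\mathcal S$ is applied to each realization. Row $x$ of $\mathcal S[\GG]$ is supported within $8\ell$ of $x$ and involves $O_\prec(1)$ entries of $\GG$, with coefficients $O(h)$. By \eqref{e:conc}, replacing $\mathcal S[\GG]$ by $\mathcal S[\E\GG]$ costs $O_\prec(h\mu\,\mathsf n_x)$. Since $\|\mathsf n\|\prec h^{-1}\|f\|$, the bound \eqref{e:dyson} follows.
\end{proof}

From the upper right block of \eqref{e:conc} and from \eqref{e:GGt} we obtain, for admissible $O$,
\begin{equation}\label{e:var2}
 \Var\big(h^2\langle G(z')f',OG(z)f\rangle\big)\prec\mu^2\|f'\|^2\|f\|^2 .
\end{equation}

We now solve \eqref{e:dyson}. From here on $\beta$ is a fixed trigonometric polynomial with $|\beta|\le1$, $q$ stays in a bounded set, $p=hq$ and $O=\Op_p(\beta)$. By stationarity,
\[
 h\,\E G(z)=\Op_0(g_1),\qquad h^2\,\E[G(z')^*OG(z)]=\Op_p(g_2).
\]
The symbols $g_1$ and $g_2$ are continuous because the matrices are tame.

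\begin{proposition}[moments of the resolvent]\label{p:moments}
There is a function $\lambda$ on $\cK$ with $|\lambda|\lesssim1$ and $\Im\lambda=-\sigma_\eps/2$ such that the following holds. Let $\xi\in\cK$ and $\nu=\omega_\eps(\xi)$. Let $z=(\nu+h\alpha)^2$ and $z'=(\nu+h\alpha')^2$, where $|\alpha|,|\alpha'|\le2\ell^4$ and $\Im\alpha,\Im\alpha'\in[1/\ell,\ell]$. Set $\lambda'=\lambda+q\cdot\nabla\omega_\eps$ and $a=-i(\alpha-\overline{\alpha'})$. Then, at the point $\xi$,
\begin{align}
 2\nu g_1&=\frac{Z_\eps}{\lambda-\alpha}+O_\prec(\mu),\label{e:g1}\\
 4\nu^2g_2&=\frac{Z_\eps}{\overline{(\lambda'-\alpha')}\,(\lambda-\alpha)}
 \Big(Z_\eps\beta+\cJ_\eps(a-\cL_q^\eps)^{-1}(Z_\eps\beta)\Big)+O_\prec(\mu).\label{e:g2}
\end{align}
\end{proposition}

\begin{proof}
Write $k=k_\eps(\cdot,\nu^2)$ and $S\phi=\int S_\eps(\cdot,\xi';\nu^2)\phi(\xi')\,d^*\xi'$. Let $g$ and $\mathsf y$ be the symbols of $\E\tilde G(z)$ and $\E Y$. By \eqref{e:GGt}, $g_1=hg+O_\prec(\mu)$ and $g_2=h\mathsf y+O_\prec(\mu)$.

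\emph{Step 1: two auxiliary facts.} Suppose that the entries of $X=\Op_p(\phi)$ are $\prec1$. Then
\begin{equation}\label{e:Sfact}
 \E[\tilde V(z')X\tilde V(z)]=h\Op_p(w),\qquad\|w\|_{C^2}\prec1,\qquad w=S\phi+O_\prec(h).
\end{equation}
Indeed, $w(\xi)=h^{-1}\sum\E[\tilde V_{0y}(z')\tilde V_{x'y'}(z)]X_{yx'}e^{iy'\cdot\xi}$, and only indices of size $O(\ell)$ contribute. By \eqref{e:Vmom}, the entries of $\tilde V(z)$ and $\tilde V(z')$ differ from those of $V(\nu^2)$ by $O_\prec(h^{3/2})$ in $L^2(\Omega)$. Also $e^{ip\cdot y}=1+O_\prec(h)$. The terms of \eqref{e:S} with larger indices are exponentially small in $\ell$ by \eqref{e:Vcov}. The same holds with $p=0$ and with equal spectral parameters.

Next, let $n$ be a function on $\mathbb T^d$ with $\|n-k\|_{C^2}\prec h$ and $\Im n\le-\ell^{-2}h$. Then
\begin{equation}\label{e:plemelj}
 \|1/n\|_{L^1}\prec1,\qquad\Big|\int\frac\phi n-\int\frac\phi{k-i0}\Big|\prec h^{1/2}\|\phi\|_{C^1}.
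\end{equation}
The first bound follows from $|k|+h\prec|n|$ and the coarea formula. For the second, note that $k^2+|\nabla k|^2\gtrsim1$. The function $\rho=kn+\nabla k\cdot\nabla n$ differs from $k^2+|\nabla k|^2$ by $O_\prec(h)$ in $C^1$. Since $1/n=(k+\nabla k\cdot\nabla\log n)/\rho$,
\[
 \int\frac\phi n=\int\frac{\phi k}\rho-\int\log n\;\ddiv\frac{\phi\nabla k}\rho .
\]
The same formula holds for $k-i0$, and it shows that $|\int\phi/(k-i0)|\lesssim\|\phi\|_{C^1}$. Finally $\|\log n-\log(k-i0)\|_{L^1}\prec h^{1/2}$, as one sees by treating $\{|k|>h^{1/2}\}$ and its complement separately. This proves \eqref{e:plemelj}.

\emph{Step 2: one resolvent.} Let $h\Sigma_z$ be the symbol of $\E[\tilde V(z)\,\E\tilde G(z)\,\tilde V(z)]$. By \eqref{e:conc} and \eqref{e:Sfact}, $\|\Sigma_z\|_{C^2}\prec1$ and $\Sigma_z=Sg+O_\prec(h)$. Since $\Im\tilde G(z)\ge0$ and $\tilde V$ is self-adjoint, $\Im\Sigma_z\ge0$. Hence \eqref{e:plemelj} applies to
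\[
 n:=k_\eps(\cdot,z)-h\Sigma_z\qquad\text{and}\qquad n':=k_\eps(\cdot+p,z')-h\Sigma_{z'}(\cdot+p).
\]
The lower right block of \eqref{e:dyson} states that $ng=1+O_\prec(\mu)$. Therefore
\[
 \Sigma_z=\Sigma+O_\prec(\mu),\qquad\text{where }\Sigma:=S\big[(k-i0)^{-1}\big],
\]
and likewise $\Sigma_{z'}=\Sigma+O_\prec(\mu)$. On the level set $\{\omega_\eps=\nu\}$ define $\lambda=-Z_\eps\Sigma/(2\nu)$. Then $|\lambda|\lesssim1$. From $\Im(k-i0)^{-1}=\pi\delta(k)$ and \eqref{e:onshell} we get $\Im\lambda=-\sigma_\eps/2$. Taylor's formula and \eqref{e:onshell} give, on this level set,
\begin{equation}\label{e:nshell}
 \frac nh=\frac{2\nu}{Z_\eps}(\lambda-\alpha)+O_\prec(\mu),\qquad
 \frac{n'}h=\frac{2\nu}{Z_\eps}(\lambda'-\alpha')+O_\prec(\mu).
\end{equation}
Since $|\lambda-\alpha|\ge1/\ell$, this proves \eqref{e:g1}.

\emph{Step 3: two resolvents.} By \eqref{e:conc} and \eqref{e:Sfact}, the upper right block of \eqref{e:dyson} reads
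\[
 \overline{n'}\,\mathsf y=hvg+O_\prec(\mu),\qquad v=\beta+S\mathsf y+O_\prec(h),\qquad\|v\|_{C^2}\prec1 .
\]
The function $\mathsf d=(\overline{n'}-n)/h$ satisfies $\|\mathsf d\|_{C^1}\prec1$ and $\Im\mathsf d\ge\ell^{-2}$. We obtain
\begin{equation}\label{e:y}
 \mathsf y=\frac{hv}{\overline{n'}\,n}+O_\prec\Big(\frac\mu{|n'|}\Big)
 =\frac v{\mathsf d}\Big(\frac1n-\frac1{\overline{n'}}\Big)+O_\prec\Big(\frac\mu{|n'|}\Big).
\end{equation}
Now \eqref{e:plemelj} gives $v=\beta+2\pi i\,S[\delta(k)\,v/\mathsf d]+O_\prec(\mu)$. By \eqref{e:nshell}, on the level set,
\[
 \mathsf d=\frac{2i\nu}{Z_\eps}\,\mathsf r+O_\prec(\mu),\qquad\mathsf r:=a+\sigma_\eps-iq\cdot\nabla\omega_\eps,\qquad\Re\mathsf r\ge\Re a\ge2/\ell .
\]
By \eqref{e:onshell} and the definition of $\cJ_\eps$, the equation for $v$ becomes
\[
 Z_\eps v=Z_\eps\beta+\cJ_\eps(Z_\eps v/\mathsf r)+O_\prec(\mu).
\]
Since $\mathsf r-\cJ_\eps=a-\cL_q^\eps$, this says that $(a-\cL_q^\eps)(Z_\eps v/\mathsf r)=Z_\eps\beta+O_\prec(\mu)$. The operator $(a-\cL_q^\eps)^{-1}$ has norm at most $\ell$ in the maximum norm. Hence
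\[
 Z_\eps v=Z_\eps\beta+\cJ_\eps(a-\cL_q^\eps)^{-1}(Z_\eps\beta)+O_\prec(\mu).
\]
We insert this and \eqref{e:nshell} into the first expression in \eqref{e:y} and obtain \eqref{e:g2}.
\end{proof}

\subsubsection{Return to the time domain}\label{sss:time}

\begin{proposition}[kinetic equation for the coarse wave]\label{p:time}
Let $0\le\tau\le\ell$. Let $f\in L^2(\Z^d)$ be deterministic with $\|f\|\le1$ and $\operatorname{supp}\hat f\subset\cK$, and set $u=PU(\tau/h)P^*f$. Then, uniformly in $\tau$, $f$ and bounded $q$,
\[
 \E\Big|\langle u,Ou\rangle-\big\langle f,\Op_p\big(Z_\eps e^{\tau\cL_q^\eps}(Z_\eps\beta)\big)f\big\rangle\Big|
 \le8\max_{\cK}(1-Z_0)^{1/2}+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a contour representation.} Let $t=\tau/h$ and $\nu_j=jh$. Split $f=\sum_jf_j$, where $\hat f_j$ is the restriction of $\hat f$ to $\{\nu_j\le\omega_\eps<\nu_{j+1}\}$. We only consider $j$ with $f_j\ne0$. If $X,X'$ are bounded stationary random matrices, then $\E[X^*X']$ is a convolution. Hence
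\begin{equation}\label{e:orth}
 \E\langle Xf_j,X'f_{j'}\rangle=0\qquad\text{for }j\ne j' .
\end{equation}

Let $\chi_j(\zeta)=(1+i(\zeta-\nu_j)/(\ell h))^{-2}$. Its pole is $\zeta_j=\nu_j+i\ell h$. For $s\ge0$ the residue theorem gives
\[
 e^{-its}\chi_j(s)=\frac1{2\pi i}\int_{\R+ih/\ell}\frac{e^{-it\zeta}\chi_j(\zeta)}{s-\zeta}\,d\zeta ,
\]
and $|e^{-it\zeta}|\le e$ on the contour. Restricting the integral to the segment $\Gamma_j$ on which $|\Re\zeta-\nu_j|\le\ell^4h$ costs $O(1/\ell)$. On $\Gamma_j$ and at $\zeta_j$ we have $(s-\zeta)^{-1}=2\zeta(s^2-\zeta^2)^{-1}+O(1)$. Both errors are uniform in $s\ge0$. By the spectral theorem and \eqref{e:G},
\[
 u_j:=\frac1{2\pi i}\int_{\Gamma_j}e^{-it\zeta}\chi_j(\zeta)\,2\zeta\,G(\zeta^2)f_j\,d\zeta
\]
differs from $PU(t)\chi_j(\sqrt L)P^*f_j$ by $O(\|f_j\|/\ell)$ in norm.

For real $s$ we have $|1-\chi_j(s)|^2\le4\big(1-\ell h\Im(s-\zeta_j)^{-1}\big)$. On the support of $\hat f_j$ we apply \eqref{e:g1} with $\nu+h\alpha=\zeta_j$, that is, with $\alpha=i\ell+O(1)$. Since $\ell\Im(\lambda-\alpha)^{-1}=1+O(1/\ell)$, we obtain
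\[
 \E\|(1-\chi_j(\sqrt L))P^*f_j\|^2\le\big(4\max_\cK(1-Z_0)+o(1)\big)\|f_j\|^2 .
\]
Let $\tilde u=\sum_ju_j$. By \eqref{e:orth}, $\E\|u-\tilde u\|^2\le4\max_\cK(1-Z_0)+o(1)$. Since $\|u\|\le1$, replacing $\langle u,Ou\rangle$ by $\langle\tilde u,O\tilde u\rangle$ costs at most the error allowed in the proposition.

\emph{Step 2: the mean.} We have
\[
 \E\langle u_{j'},Ou_j\rangle=\int\overline{\hat f_{j'}(\xi+p)}\,\hat f_j(\xi)\,\mathcal I(\xi)\,d^*\xi,
\]
where, with $\nu=\omega_\eps(\xi)$, $\zeta=\nu+h\alpha\in\Gamma_j$ and $\zeta'=\nu+h\alpha'\in\Gamma_{j'}$,
\[
 \mathcal I=\frac1{4\pi^2}\iint\overline{e^{-i\tau\alpha'}\chi_{j'}(\zeta')}\;e^{-i\tau\alpha}\chi_j(\zeta)\;4\overline{\zeta'}\zeta\,g_2\;d\alpha\,d\alpha' .
\]
For each $\xi$ at most one pair $(j,j')$ contributes, and for this pair $|\nu-\nu_j|+|\nu-\nu_{j'}|\lesssim h$. We insert \eqref{e:g2}, at the cost $O_\prec(\mu)$. The bracket in \eqref{e:g2} is $O(\ell)$, so extending both integrals to the full line $\Im\alpha=1/\ell$ costs $O(1/\ell)$. Since
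\[
 (a-\cL_q^\eps)^{-1}=\int_0^\infty e^{is\alpha}\,\overline{e^{is\alpha'}}\,e^{s\cL_q^\eps}\,ds,
\]
the double integral factorizes. Set
\[
 \Psi(s)=\frac1{2\pi i}\int_{\R+i/\ell}\frac{e^{-is\alpha}\chi_j(\nu+h\alpha)}{\lambda-\alpha}\,d\alpha ,
\]
and define $\Psi'$ in the same way with $j'$ and $\lambda'$. Then
\[
 \mathcal I=Z_\eps\Big((\overline{\Psi'}\Psi)(\tau)\,Z_\eps\beta+\int_0^\infty(\overline{\Psi'}\Psi)(\tau-s)\,\cJ_\eps e^{s\cL_q^\eps}(Z_\eps\beta)\,ds\Big)+o(1).
\]

For $s<0$ we move the contour to $\Im\alpha=\ell/2$ and find $|\Psi(s)|+|\Psi'(s)|\lesssim e^{-\ell|s|/2}$. So the range $s>\tau$ contributes $O(1/\ell)$ to the last integral. For $s\ge0$ the residue theorem gives $\Psi(s)=\chi_j(\nu+h\lambda)e^{-is\lambda}$. Therefore
\[
 (\overline{\Psi'}\Psi)(s)=(1+O(1/\ell))\,e^{s(iq\cdot\nabla\omega_\eps-\sigma_\eps)},
\]
with a prefactor that does not depend on $s$. What remains is Duhamel's formula for $\cL_q^\eps=(iq\cdot\nabla\omega_\eps-\sigma_\eps)+\cJ_\eps$. Thus $\mathcal I=Z_\eps e^{\tau\cL_q^\eps}(Z_\eps\beta)+o(1)$, uniformly in $\xi$. Summing over $j$ and $j'$ shows that $\E\langle\tilde u,O\tilde u\rangle$ has the asserted value up to $o(1)$.

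\emph{Step 3: the fluctuations.} Let $\vartheta$ be a smooth function with $1_{[-1,1]}\le\vartheta\le1_{[-2,2]}$, and let
\[
 \Theta_j=\Op_0\big(\vartheta(\mu^{1/2}h^{-1}k_\eps(\cdot,\nu_j^2))\big).
\]
For $\zeta\in\Gamma_j$ and $z=\zeta^2$ we have $|z-\nu_j^2|\prec h$. Hence $|k_\eps(\cdot,\Re z)|\ge\frac12\mu^{-1/2}h$ on the support of the symbol of $1-\Theta_j$, and so $h\|(1-\Theta_j)D\|\,\|D\|\lesssim\mu^{1/4}$. Lemma~\ref{l:factor}, \eqref{e:negl} and \eqref{e:GGt} give $\E\|(1-\Theta_j)u_j\|^2\prec\mu^{1/2}\|f_j\|^2$. By \eqref{e:orth}, $\langle\tilde u,O\tilde u\rangle$ differs by $o(1)$ in $L^1(\Omega)$ from
\[
 \sum_{j,j'}\langle u_{j'},\Theta_{j'}O\Theta_ju_j\rangle .
\]
Because $\partial_zk_\eps\le-1$ on the real axis, $\Theta_{j'}O\Theta_j$ vanishes unless $|j-j'|\lesssim\mu^{-1/2}$. These operators are admissible. By \eqref{e:var2} and Minkowski's inequality, each term has standard deviation $\prec\mu\|f_j\|\|f_{j'}\|$. The sum therefore has standard deviation $\prec\mu^{1/2}$. Hence $\langle\tilde u,O\tilde u\rangle$ differs from its mean by $o(1)$ in $L^1(\Omega)$.
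\end{proof}

\subsubsection{The proof of Theorem~\ref{t:main}}\label{sss:end}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Set $\gamma=d\kappa/2$. We may assume $|\beta|\le1$. By \eqref{e:data} we may also assume that $\hat\psi_\eps$ is supported in $\{1/R\le|\xi|\le R\}$.

Fix $0<\theta<\frac12\Lambda^{-1/2}$ and choose the mesh size $H=\eps\lfloor\theta/(R\eps)\rfloor$, which tends to $\theta/R$. We measure lengths and times in units of $H$. This replaces
\[
 (\eps,\ \xi,\ \tau_\eps,\ q_\eps)\qquad\text{by}\qquad(\eps/H,\ H\xi,\ H^{-d-1}\tau_\eps,\ H^{d+1}q_\eps).
\]
By homogeneity, $e^{\tau\cL_q}$ and $\tau q\cdot\mathsf Dq$ are invariant under this change. In the new units, $1/\eps$ is an integer and $\tau_\eps\le\ell$ for small $\eps$. The Fourier supports lie in a fixed compact set $\cK\subset\{0<|\xi|\le\theta\}$. The symbol has become $\beta_\eps=\beta(\cdot/H)$, which converges locally uniformly. In the rest of the proof, the constants in $O(\theta)$ depend only on $d$ and $\Lambda$.

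Choose a trigonometric polynomial $\beta^\sharp$ with $|\beta^\sharp|\le1$ such that $|\beta_\eps-\beta^\sharp|\le\theta$ on $\{|\xi|\le1\}$ for small $\eps$. Then $|\beta_\eps-\beta^\sharp|\le\theta+2|\xi|$ on $\R^d$. Conservation of energy gives
\[
 \|\nabla U(t)\psi_\eps\|\le\|\sqrt L\,\psi_\eps\|\le\sqrt\Lambda\,\theta\qquad\text{for all }t .
\]
Hence replacing $\beta_\eps$ by $\beta^\sharp$ changes $\cW_\eps$ by $O(\theta)$.

Let $f=P\psi_\eps$ and $u=PU(t_\eps)P^*f$. The same gradient bound and \eqref{e:poincare}, used at the times $0$ and $t_\eps$, give $\|U(t_\eps)\psi_\eps-P^*u\|=O(\theta)$. The operator $\beta^\sharp(-i\nabla)$ is a combination of integer translations, so $\beta^\sharp(-i\nabla)P^*=P^*\Op_0(\beta^\sharp)$. Therefore
\[
 \cW_\eps(t_\eps;p_\eps,\beta_\eps)=\langle u,\Op_{p_\eps}(\beta^\sharp)u\rangle+O(\theta)+O(|p_\eps|).
\]
On $[-\pi,\pi]^d$ we have $\hat f=\mathsf s\,\hat\psi_\eps$, and $\mathsf s=1+O(\theta)$ on $\cK$. Also $Z_\eps=1+O(\theta)+o(1)$ on all level sets of $\omega_\eps$ that meet $\cK$. Proposition~\ref{p:time} and the contractivity of the semigroup yield
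\[
 \E\,\big|\cW_\eps(t_\eps;p_\eps,\beta_\eps)-\cW_\eps\big(0;p_\eps,e^{\tau_\eps\cL^\eps_{q_\eps}}\beta^\sharp\big)\big|\le O(\theta)+o(1).
\]

By Lemma~\ref{l:semigroup}, we may replace the last symbol by $e^{\tau\cL_q}\beta^\sharp$ in case (a) and by $e^{-q\cdot\mathsf Dq}\langle\beta^\sharp\rangle$ in case (b). The shells that meet $\cK$ lie in the unit ball, so changing $\beta^\sharp$ back to $\beta_\eps$ costs at most $\theta$. After undoing the scaling, we see that the limit superior of each expectation in the theorem is $O(\theta)$. Since $\theta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\end{document}
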